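\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\title[Hermitian forms and rigidity of Dunkl systems]{Flat Hermitian forms and rigidity of Dunkl systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{coroC}{Corollary C}
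\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}

\begin{document}

\begin{abstract}
We prove that every irreducible Dunkl system of rank at least three with nonzero real exponents admits a nontrivial flat Hermitian form. This answers a question of Couwenberg, Heckman and Looijenga in all ranks other than two, where the answer is known to be negative. For positive exponents we also prove that the underlying arrangement is infinitesimally rigid. Thus the stable weighted hyperplane arrangements in $\PP^n$, $n\geq 2$, that attain equality in the Miyaoka--Yau inequality are rigid, as expected by de Borbon and Panov.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $V$ be a Hermitian vector space of dimension $r$, and let $\A$ be a finite set of linear hyperplanes, with complement $V^\circ$. For $H\in\A$, let $h_H$ be a linear equation of $H$ and $P_H$ the orthogonal projection onto $H^\perp$. A choice of nonzero real numbers $\kappa_H$, the \emph{exponents}, determines a pencil of connections on the tangent bundle of $V^\circ$:
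\begin{equation}\label{pencil}
\nabla^t:=\dd-t\sum_{H\in\A}\kappa_HP_H\frac{\dd h_H}{h_H}.
\end{equation}
Following Couwenberg, Heckman and Looijenga \cite{CHL05}, we call these data an \emph{irreducible Dunkl system of rank $r$} when:
\begin{itemize}
\item the connections $\nabla^t$ are flat,
\item the projections $P_H$ act irreducibly on $V$.
\end{itemize}
Examples come from the Lauricella hypergeometric systems, from complex reflection groups, and from their restrictions. The next result attaches Fubini--Study, Euclidean and complex hyperbolic structures to a Dunkl system. It underlies the construction in \cite{CHL05} of ball quotients generalizing those of Deligne--Mostow and Barthel--Hirzebruch--H\"ofer.

\begin{theo}\textup{\cite[Sect.~3]{CHL05}}\label{CHL}
Consider an irreducible Dunkl system of rank $r\geq2$ with positive exponents and $\sum\kappa_H=r$. Assume that there is a real analytic family $(\Phi_t)_{t\geq0}$ of nonzero Hermitian forms such that $\Phi_t$ is $\nabla^t$-flat and $\Phi_0$ is the inner product of $V$. Then $\Phi_t$ is positive definite for $t<1$, positive semidefinite with kernel spanned by the Euler field for $t=1$, and of signature $(r-1,1)$ for $t>1$ close to $1$.
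\end{theo}

The existence of $\Phi_t$ is a hypothesis in this theory. Its authors ask whether a Dunkl system with real exponents always has a nontrivial flat Hermitian form, and suggest that it probably does not \cite[p.~112]{CHL05}. The following is known:
\begin{itemize}
\item such forms exist for Lauricella systems and for reflection arrangements \cite{CHL05};
\item de Borbon and Panov showed that general Dunkl systems of rank two have no such form \cite{dBP22};
\item for positive exponents with $\sum\kappa_H=r$, Panov \cite{Pan09} in rank three and de Borbon and Panov \cite{dBP25} in general constructed a flat K\"ahler metric on $\PP(V)$ with cone angles $2\pi(1-\kappa_H)$. Its connection comes from an existence theorem rather than from \eqref{pencil}.
\end{itemize}

We show that rank two is the only exception.

\begin{theoA}
For every irreducible Dunkl system of rank $r\geq3$, there is a real analytic family $(\Phi_t)_{t\in\R}$ of nonzero Hermitian forms such that $\Phi_t$ is $\nabla^t$-flat and $\Phi_0$ is the inner product of $V$.
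\end{theoA}

The exponents may have arbitrary signs. In particular, the hypothesis of Theorem~\ref{CHL} always holds when $r\geq3$.

Irreducible Dunkl systems with positive exponents correspond to the stable weighted arrangements in $\PP(V)$ that attain equality in the Miyaoka--Yau inequality \cite{dBP24,dBP26}; see Remark~\ref{criterion}. In the introduction of \cite{dBP24}, de Borbon and Panov express the belief that these arrangements are rigid when $\dim\PP(V)\geq2$. The real ones are related to $\vee$-systems \cite{dBPV26}, whose deformations were studied on the known examples of rank three by Schreiber and Veselov \cite{SV14}. Our second result confirms this belief.

\begin{theoB}
Consider an irreducible Dunkl system of rank $r\geq3$ with positive exponents.
\begin{enumerate}
\item[$(i)$] Every first order deformation of $\A$ that preserves its intersections of codimension two is induced by an endomorphism of $V$.
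\item[$(ii)$] If $A_H$ are projections with kernel $H$ such that $\dd-\sum\kappa_HA_H\,\dd h_H/h_H$ is flat, then $A_H=P_H$ for all $H$.
\end{enumerate}
\end{theoB}

Together, the two theorems show that these systems share some arithmetic properties of reflection groups and their Hecke algebras.

\begin{coroC}
Let $r\geq3$.
\begin{enumerate}
\item[$(i)$] Up to linear isomorphism, only finitely many arrangements with a given number of hyperplanes underlie an irreducible Dunkl system of rank $r$ with positive exponents. Each is defined over a number field that is totally real or CM.
\item[$(ii)$] If the exponents of such a system are rational, there is an integer $N\geq1$ such that the trace of the monodromy of $\nabla^t$ along any loop is a Laurent polynomial in $e^{2\pi it/N}$ whose coefficients are algebraic integers.
\end{enumerate}
\end{coroC}

Statement $(ii)$ should be compared with the periodic pencils of Etingof and Varchenko \cite{EV24}.

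\medskip
\emph{Strategy of the proof}\\
We use the idea that a pair is uniformized through the polystability of its canonical extension on an adapted cover. For log Fano pairs with standard coefficients this is due to Dailly \cite{Dai25,Dai26}, building on Tian \cite{Tia92}. We apply it to the pair $(\PP(V),t\sum\kappa_HH)$ for small $t$. In \cite{Dai26} polystability is deduced from a K\"ahler--Einstein metric. Here the inner product of $V$ is enough, even when some coefficients are negative. For positive coefficients, our bundle is a close relative of the parabolic bundles of \cite{Pan09,dBP24}.

The adapted canonical extension then carries two flat connections: the Dunkl connection, and a unitary one given by the Kobayashi--Hitchin correspondence. The main point is that they coincide. By Hodge theory, every connection on the line joining them is flat, and a counting argument shows that there is no such line in rank at least three.

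For Theorem~B the difference of two flat connections is replaced by a first order variation. We control it with a formula that recovers the normal plane of a point of multiplicity at least four from the arrangement and its exponents.

\section{Setup}

\subsection{Flats of a Dunkl system}

We fix an irreducible Dunkl system of rank $r\geq3$.

\begin{nota}
The inner product is linear in its first variable. We write $v^*:=\langle\cdot,v\rangle$, and $\|\cdot\|$ is the Hilbert--Schmidt norm. We choose unit vectors $v_H\in H^\perp$ and take $h_H=v_H^*$, so that $P_H=v_H\otimes v_H^*$. Parallel transport of $\nabla^t$ along a loop $\gamma$ is denoted $\rho_t(\gamma)$. It is an entire function of $t$.
\end{nota}

\begin{defi}
A \emph{flat} is an intersection $M$ of hyperplanes of $\A$. We denote by $P_M$ the orthogonal projection onto $M^\perp$, and we set
$$
\kappa_M:=\frac{1}{\codim M}\sum_{H\supset M}\kappa_H.
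$$
The flat $M$ is \emph{irreducible} if the $P_H$ with $H\supset M$ act irreducibly on $M^\perp$. The letter $L$ always denotes a flat of codimension two. It is \emph{double} if it lies in exactly two hyperplanes, and \emph{multiple} otherwise. We let $b_H$ be the number of multiple flats $L\subset H$.
\end{defi}

Call two hyperplanes \emph{adjacent} if their normals are not orthogonal. A flat is irreducible exactly when the hyperplanes containing it form a connected graph. In particular, multiple flats are irreducible.

For constant endomorphisms $A_H$, the connection $\dd-\sum\kappa_HA_H\,\dd h_H/h_H$ is flat if and only if
\begin{equation}\label{flat}
\Big[A_H,\sum_{K\supset L}\kappa_KA_K\Big]=0\qquad\text{whenever }L\subset H;
\end{equation}
see \cite[Sect.~2]{CHL05}. In this case $\sum_{K\supset M}\kappa_KA_K$ commutes with $A_H$ for every flat $M\subset H$, as one sees by summing over $L\supset M$. For $A_H=P_H$, it follows that the two hyperplanes through a double flat have orthogonal normals, and that
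\begin{equation}\label{tight}
\sum_{H\supset M}\kappa_HP_H=\kappa_MP_M\qquad\text{for every irreducible flat }M.
\end{equation}
For $M=0$ this reads $\sum\kappa_HP_H=\kappa_0\,\id$. The hyperplanes containing an irreducible flat $M$ define an irreducible Dunkl system on $M^\perp$, the \emph{localization} at $M$.

For $L\subset H$, put $\kappa_{H,L}:=\kappa_L$ if $L$ is multiple, and $\kappa_{H,L}:=\kappa_{H'}$ if $L=H\cap H'$ is double. Grouping the hyperplanes by their intersection with $H$, we obtain
\begin{equation}\label{restricted}
\sum_{L\subset H}\kappa_{H,L}P_Lz=\kappa_0z\qquad(z\in H).
\end{equation}

When $r=3$ we speak of the \emph{points} and \emph{lines} of $\A$ in $\PP(V)$. The same letter then denotes a point and a unit vector spanning it.

\begin{lemm}\label{combinatorics}
Let $H\in\A$.\\
$(i)$ If $r=3$, then $H$ contains at least three points of $\A$.\\
$(ii)$ The irreducible flats $M\subset H$ of codimension three have intersection $0$.
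\end{lemm}

\begin{proof}
$(i)$ There are at least two points on $H$, because the lines are not concurrent. Assume that there are only two, $p$ and $p'$. Let $K\ni p$ and $K'\ni p'$ be lines other than $H$. Then $K\cap K'$ is double, so $v_K\perp v_{K'}$. If $p$ and $p'$ are both multiple, the planes $p^\perp$ and $p'^\perp$ are orthogonal, which is absurd. If $p'=H\cap K'$ is double, then $v_{K'}$ is orthogonal to all the other normals, contradicting irreducibility.

$(ii)$ The adjacency graph has diameter at most two. Indeed, suppose that $K_0,K_1,K_2,K_3$ is a shortest path. The flat $K_1\cap K_2$ is multiple, so it lies in a third hyperplane, with normal $av_{K_1}+bv_{K_2}$ and $ab\neq0$. This hyperplane is adjacent to $K_0$ and to $K_3$, a contradiction.

Hence $H$ and any $K\in\A$ belong to a connected set of hyperplanes whose normals span a space of dimension at most three. By connectedness of the graph, we can enlarge this set until the dimension is three. So the spaces $M^\perp$ in the statement contain all the normals between them, and they span $V$.
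\end{proof}

\subsection{Approximation by rational exponents}

Adapted covers require rational exponents. To obtain them we use the quadratic form
$$
q(\kappa):=r\kappa_0^2+\sum_H(b_H-1)\kappa_H^2-2\sum_{L\text{ multiple}}\kappa_L^2
$$
on $\R^\A$. Up to a negative factor, it is the Hirzebruch quadratic form of \cite{dBP24}. The next proof adapts the frame potential argument of \cite{dBP26} to exponents of both signs.

\begin{lemm}\label{rational}
The data $(v_H,\kappa_H)_H$ are a limit of data $(v'_H,\kappa'_H)_H$ defining irreducible Dunkl systems with rational exponents.
\end{lemm}

\begin{proof}
For a traceless Hermitian endomorphism $X$, let $v'_H$ be the normalization of $e^{\pm X}v_H$, the sign being that of $\kappa_H$. Let $P'_H:=v'_H\otimes v_H'^*$. The derivative of $\sum\kappa_HP'_H$ at $0$ in the direction $X$ has scalar product with $X$ equal to
$$
2\sum_H|\kappa_H|\left(|Xv_H|^2-\langle Xv_H,v_H\rangle^2\right).
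$$
By irreducibility this is positive for $X\neq0$. The implicit function theorem therefore gives $X=X(\kappa')$, for $\kappa'$ near $\kappa$, with $X(\kappa)=0$ and $\sum\kappa'_HP'_H=\kappa'_0\,\id$. Put $S'_L:=\sum_{H\supset L}\kappa'_HP'_H$. Since two hyperplanes meet in exactly one $L$, expanding $\|\sum\kappa'_HP'_H\|^2$ gives
\begin{equation}\label{defect}
q(\kappa')=\sum_{L\text{ multiple}}\left(\|S'_L\|^2-2\kappa_L'^2\right)+2\sum_{H\cap K\text{ double}}\kappa'_H\kappa'_K|\langle v'_H,v'_K\rangle|^2.
\end{equation}

All these terms are nonnegative. For a double flat, either the exponents have the same sign, or $v'_H$ and $v'_K$ are still orthogonal. Let $L$ be multiple with $\kappa'_L\geq0$, and let $P$ be the orthogonal projection onto the plane $e^XL^\perp$. This plane contains the $v'_H$ with $H\supset L$ and $\kappa_H>0$. Hence $\tr(PS'_L)\geq2\kappa'_L$, with equality only if the plane contains all the $v'_H$ with $H\supset L$. We get
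$$
\|S'_L\|^2-2\kappa_L'^2\geq\|S'_L-\kappa'_LP\|^2\geq0.
$$
If the left-hand side vanishes, then $S'_L=\kappa'_LP$, and so all these $v'_H$ lie in the plane. When $\kappa'_L\leq0$, the same argument applies to $e^{-X}L^\perp$.

Thus $q\geq0$ near $\kappa$, while $q(\kappa)=0$ by \eqref{tight}. So $\kappa$ lies in the kernel of $q$, which is a rational subspace. Take $\kappa'$ rational, in this kernel and close to $\kappa$. Every term of \eqref{defect} vanishes. The new arrangement then has the same incidences in codimension two and satisfies \eqref{flat}. It is irreducible because irreducibility is an open condition.
\end{proof}

\begin{rema}\label{criterion}
An arrangement with positive weights $\kappa_H$ is \emph{stable} if $\kappa_M<\kappa_0$ for every flat $M\neq0,V$. By the Kempf--Ness theorem, there is then an inner product with $\sum\kappa_HP_H=\kappa_0\,\id$. Identity \eqref{defect} gives the Miyaoka--Yau inequality $q(\kappa)\geq0$, with equality if and only if this inner product defines a Dunkl system \cite{dBP26}. Conversely, an irreducible Dunkl system with positive exponents is stable, as one sees by computing $\tr(P_M\sum\kappa_HP_H)$. So, for positive exponents, the existence of a Dunkl inner product depends only on the exponents and the intersection lattice.
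\end{rema}

\section{Stability of the canonical extension on an adapted cover}\label{stability}

In this section the exponents are rational, and $t$ is a rational number with
$$
0<t<t_0:=\Big(2\sum_H|\kappa_H|\Big)^{-1}.
$$

\subsection{The adapted canonical extension}

Let $W\subset V$ be a general subspace of dimension three, and let $H_\infty=\{h_\infty=0\}$ be a general hyperplane. The hyperplanes of $\A$ cut out lines in $\PP(W)$, whose intersection points correspond to the flats $L$. Let $U\subset\PP(W)$ be the complement of these lines and of $H_\infty$. By \eqref{tight}, the connection
$$
\nabla:=\nabla^t+t\kappa_0\frac{\dd h_\infty}{h_\infty}
$$
descends to the trivial bundle $V\otimes\OO_U$. Let $\VV_t$ be its local system of flat sections. By the Zariski--Lefschetz theorem, every loop in $V^\circ$ is homotopic to one in $W\setminus H_\infty$. Hence $\rho_t$ is unitary as soon as $\VV_t$ is. The same holds for any other connection with constant residues satisfying \eqref{flat} and having the same sum.

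Let $S\to\PP(W)$ be the blow-up of the multiple points. Then $D:=S\setminus U$ has simple normal crossings. Near a general point of a component $\{u=0\}$ of $D$, we have $\nabla=\dd-R\,\dd u/u$ up to holomorphic terms, where:
\begin{itemize}
\item $R=t\kappa_HP_H$ along the strict transform of $H$,
\item $R=t\kappa_LP_L$ along the exceptional curve over $L$,
\item $R=-t\kappa_0\,\id$ along $H_\infty$.
\end{itemize}
In each case $R$ is diagonalizable and its eigenvalues $\lambda_i$ satisfy $|\lambda_i-\lambda_j|<1$. By the normal form of nonresonant logarithmic connections \cite{YT76}, there is a holomorphic frame $(e_i)$ of $V\otimes\OO_S$, made of eigenvectors of $R$ along $\{u=0\}$, such that
\begin{equation}\label{frame}
u^{\lambda_1}e_1,\ \dots,\ u^{\lambda_r}e_r\quad\text{are flat.}
\end{equation}

Kawamata's covering lemma \cite[Thm.~1-1-1]{KMM87} provides a smooth projective surface $Y$ and a finite Galois morphism $f:Y\to S$, with group $G$, whose ramification indices along $D$ clear the denominators of all the $\lambda_i$. Then $f^*\VV_t$ has trivial monodromy around each component of $f^{-1}(D)$, so it extends to a local system $\VV_Y$ on $Y$.

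\begin{defi}
We denote by $\E:=\VV_Y\otimes\OO_Y$ the associated $G$-equivariant vector bundle. Its flat connection is still denoted $\nabla$.
\end{defi}

\begin{rema}
By the Euler sequence, the canonical extension of $\PP(V)$ is $V\otimes\OO(1)$. For positive exponents, \eqref{frame} identifies $\E$, away from the exceptional curves and up to a twist, with the adapted canonical extension of $(\PP(V),t\sum\kappa_HH)$ restricted to a general plane. The real Chern classes of $\E$ vanish because $\nabla$ is flat. This plays the role of the Miyaoka--Yau equality in \cite[Cor.~B]{Dai26}.
\end{rema}

\subsection{Polystability}

We now establish the following statement.

\begin{prop}\label{polystable}
The bundle $\E$ is polystable with respect to a $G$-invariant ample class, and $\VV_t$ is irreducible.
\end{prop}

\begin{proof}
Let $\F\subset\E$ be a $G$-invariant saturated subsheaf of rank $k$, with $0<k<r$. By Galois descent it agrees generically with the pull-back of a saturated subsheaf $F\subset V\otimes\OO_{\PP(W)}$. The map $\det F\to\bigwedge^kV\otimes\OO$ is given by a homogeneous polynomial $\sigma$, of some degree $e\geq0$, with values in $\bigwedge^kV$ and with finitely many zeros in $\PP(W)$. Let $I\subset\A$ consist of the hyperplanes such that, at a general point of the corresponding line,
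$$
\kappa_H>0\text{ and }F\not\subset H,\qquad\text{or}\qquad\kappa_H<0\text{ and }v_H\in F.
$$
Express $\sigma$ in the flat frame \eqref{frame}. Its order in $u$ is $-t\kappa_H$ along $H\in I$, it is $0$ along $H\notin I$, and it is $kt\kappa_0$ along $H_\infty$. Restricting to the preimage of a general line $\ell$, we find
\begin{equation}\label{degree}
\frac{c_1(\F)\cdot f^*\ell}{\deg f}=-e+t\Big(k\kappa_0-\sum_{H\in I}\kappa_H\Big).
\end{equation}

If $e\geq1$, this is negative because $t<t_0$. If $e=0$, then $F$ is a constant subspace of $V$. Let $P$ be the orthogonal projection onto it. By the definition of $I$,
$$
\sum_{H\in I}\kappa_H\geq\sum_{H\in\A}\kappa_H|Pv_H|^2=k\kappa_0.
$$
Equality would force every $v_H$ to lie in $F$ or in $F^\perp$, which irreducibility excludes. So the integer $c_1(\F)\cdot f^*\ell$ is at most $-1$. In particular $\VV_t$ is irreducible, since a flat subbundle has degree zero.

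Fix a $G$-invariant ample class $\alpha$. The $\alpha$-degrees of subsheaves of $\E$ are bounded above. For small rational $\varepsilon>0$, every $\F$ as above therefore has negative degree with respect to the ample class $f^*\ell+\varepsilon\alpha$. The maximal destabilizing subsheaf of $\E$ is $G$-invariant, so $\E$ is semistable. Its socle is also $G$-invariant, so $\E$ is polystable, as in \cite[Lemma~3.2.3]{HL10}.
\end{proof}

A polystable bundle with vanishing real Chern classes has a unique flat unitary connection compatible with its holomorphic structure \cite{Don85,UY86}. We denote by $\nabla'$ this connection on $\E$. By uniqueness it is $G$-invariant.

\subsection{The difference of the two connections}

\begin{nota}
To a family $z=(z_H)$ of vectors $z_H\in H$ we attach the endomorphisms
$$
B_H:=\begin{cases}z_H\otimes v_H^*&\text{if }\kappa_H>0,\\ v_H\otimes z_H^*&\text{if }\kappa_H<0,\end{cases}
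\qquad A_H(s):=P_H+sB_H\quad(s\in\C).
$$
Each $A_H(s)$ is a projection of rank one. Its kernel is $H$ if $\kappa_H>0$, and its image is $H^\perp$ if $\kappa_H<0$. For a flat $M$ of codimension at least two, we put $B_M:=\sum_{H\supset M}\kappa_HB_H$.
\end{nota}

\begin{lemm}\label{forms}
Every $\beta\in H^0(Y,\Omega^1_Y\otimes\End\E)^G$ is the pull-back of $t\sum\kappa_HB_H\,\dd h_H/h_H$ for some family $z$. Moreover $B_L(V)\subset L$ if $L$ is multiple and $\kappa_L>0$.
\end{lemm}

\begin{proof}
The form $\beta$ descends to a rational $\End(V)$-valued $1$-form on $S$ that is regular on $U$. Near a general point of a component of $D$, take coordinates $(u,w)$ and write
$$
\beta e_j=\sum_i\Big(a_{ij}\frac{\dd u}{u}+b_{ij}\,\dd w\Big)e_i.
$$
In the frame \eqref{frame}, the $(i,j)$ entry is multiplied by $u^{\lambda_j-\lambda_i}$, and it must pull back to a holomorphic form. Hence
$$
\operatorname{ord}_ua_{ij}+\lambda_j-\lambda_i>0,\qquad\operatorname{ord}_ub_{ij}+\lambda_j-\lambda_i\geq0.
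$$
Since $|\lambda_j-\lambda_i|<1$, the functions $a_{ij}$ and $b_{ij}$ are holomorphic, and $a_{ij}$ vanishes on $\{u=0\}$ unless $\lambda_j>\lambda_i$.

By Hartogs' theorem, $\beta$ is a section of $\Omega^1_S(\log D)\otimes\End(V)$. Its residues are holomorphic on compact curves, hence constant. The vanishing of the $a_{ij}$ says that the residue along $H_\infty$ is zero, and that the residue along $H$ has the form $t\kappa_HB_H$. These residues sum to zero by the residue theorem on a general line. So $\beta-t\sum\kappa_HB_H\,\dd h_H/h_H$ is a regular $1$-form on $\PP(W)$, and it vanishes. The last claim is the condition on the $a_{ij}$ along the exceptional curve over $L$.
\end{proof}

\begin{prop}\label{line}
There is a family $z$ such that:\\
$(i)$ the projections $A_H(s)$ satisfy \eqref{flat} for every $s\in\C$,\\
$(ii)$ the connection $\dd-t\sum\kappa_HA_H(1)\,\dd h_H/h_H$ on $V^\circ$ is unitary.
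\end{prop}

\begin{proof}
Apply Lemma~\ref{forms} to $\beta:=\nabla-\nabla'$. On a compact K\"ahler manifold, a holomorphic $1$-form with values in a flat unitary bundle is closed. Thus $\dd_{\nabla'}\beta=0$, and the flatness of $\nabla=\nabla'+\beta$ gives $\beta\wedge\beta=0$. It follows that $\nabla-s\beta$ is flat on $U$ for every $s$. The criterion \eqref{flat} for the line arrangement in $\PP(W)$ is the same as for $\A$, which proves $(i)$. Statement $(ii)$ holds because $\nabla-\beta=\nabla'$ is unitary.
\end{proof}

\section{Proof of Theorem A}

Until Section~\ref{end} we keep the assumptions of Section~\ref{stability}, and $z$ is the family given by Proposition~\ref{line}. We will show that $z=0$.

Replacing $\kappa$ by $-\kappa$ and $A_H(s)$ by $A_H(\bar s)^*$ preserves both the family $z$ and condition \eqref{flat}. We refer to this as \emph{taking adjoints}.

\subsection{Reduction to rank three}

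Let $M$ be an irreducible flat of codimension at least two, and put
$$
S_M(s):=\sum_{H\supset M}\kappa_HA_H(s)=\kappa_MP_M+sB_M.
$$
This endomorphism commutes with $A_H(s)$ for every $H\supset M$.

\begin{lemm}\label{nonnull}
If $\kappa_M>0$, then $\kappa_M^{-1}S_M(s)$ is a projection with kernel $M$. For $H\supset M$, the map $A_H(s)$ vanishes on $M$ and satisfies $S_M(s)A_H(s)=\kappa_MA_H(s)$.

If $\kappa_M<0$, then $A_H(s)$ has image in $M^\perp$ for every $H\supset M$.
\end{lemm}

\begin{proof}
The second statement follows from the first by taking adjoints. The first consists of polynomial identities in $s$, so we may assume that $s$ is small. Write $V=V_1(s)\oplus V_0(s)$, according to the eigenvalues of $S_M(s)$ that are close to $\kappa_M$ and close to $0$. For $H\supset M$, the rank one map $A_H(s)$ preserves both summands and is nonzero on $V_1(s)$. So it vanishes on $V_0(s)$ and has image in $V_1(s)$.

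These maps act irreducibly on $V_1(s)$, since they do for $s=0$. Hence $S_M(s)$ is a scalar on $V_1(s)$, and its trace shows that the scalar is $\kappa_M$. Finally, \eqref{tight} and $\kappa_M>0$ imply that the $v_H$ with $H\supset M$ and $\kappa_H>0$ span $M^\perp$. For these hyperplanes $\ker A_H(s)=H$. Therefore $V_0(s)\subset M$, and equality holds by dimension.
\end{proof}

When $\kappa_M=0$ we use unitarity instead.

\begin{lemm}\label{null}
If $\kappa_M=0$, then $z_H\in M^\perp$ for every $H\supset M$.
\end{lemm}

\begin{proof}
We may assume $M\neq0$. Since $S_M(s)=sB_M$, the endomorphism $B_M$ commutes with the $P_H$ for $H\supset M$. So it preserves $M$ and is a scalar on $M^\perp$. Each $B_H$ with $H\supset M$ is traceless and maps $M$ into $M^\perp$. Hence $B_M=0$ and $S_M(1)=0$.

Choose a general point $y\in M$ and a general plane $\Pi\subset M^\perp$. Pull back the unitary connection of Proposition~\ref{line} by the map $(\lambda,x)\mapsto y+\lambda x$, where $\lambda\in\C$ and $x\in\Pi$. The residue along $\{\lambda=0\}$ is a multiple of $S_M(1)=0$. So the connection and its flat metric extend across $\{\lambda=0\}$, away from the hyperplanes $H\supset M$. Restricting to $\{\lambda=0\}$, we see that
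$$
\nabla_M:=\dd-t\sum_{H\supset M}\kappa_HA_H(1)\frac{\dd h_H}{h_H}
$$
is a unitary connection on $V\otimes\OO$ over the punctured projective line $\PP(\Pi)$.

Regard $m\in M$ as a constant section. Near the puncture $H$ there is a flat frame $u^{t\kappa_H}e_1,e_2,\dots,e_r$, where $e_1(0)$ spans the image of $A_H(1)$ and the other $e_i(0)$ span its kernel. If $\kappa_H<0$, every holomorphic section is bounded for the flat metric. If $\kappa_H>0$, then $m\in H=\ker A_H(1)$, so the $e_1$-coordinate of $m$ is $O(u)$ and $m$ is again bounded. The squared norm of $m$ is therefore a bounded subharmonic function on a punctured sphere. It is constant, which forces $\nabla_Mm=0$. Thus $A_H(1)m=0$, and this gives $z_H\perp m$ when $\kappa_H<0$.

The same argument applies to the section $m^*$ of the dual bundle. It is bounded near a puncture with $\kappa_H>0$ because every holomorphic section is, and near a puncture with $\kappa_H<0$ because $m^*(v_H)=0$. We obtain $m^*\circ A_H(1)=0$, and this gives $z_H\perp m$ when $\kappa_H>0$.
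\end{proof}

By these two lemmas, either all the $A_H(s)$ with $H\supset M$ preserve $M$, or they all preserve $M^\perp$. In both cases the compressions $P_MA_H(s)P_M$ still satisfy \eqref{flat}. They are the projections attached to the family $(P_Mz_H)_{H\supset M}$ for the localization at $M$. When $\codim M=3$, Lemma~\ref{null} applied to the flats $L\supset M$ shows that this family satisfies the hypotheses of the next proposition.

\subsection{The case of rank three}

\begin{prop}\label{rankthree}
Consider an irreducible Dunkl system of rank three and a family $z$ such that:
\begin{itemize}
\item the $A_H(s)$ satisfy \eqref{flat} for every $s$,
\item $z_H\perp p$ whenever $p\in H$ is a multiple point with $\kappa_p=0$.
\end{itemize}
Then $z=0$.
\end{prop}

\begin{proof}
Let $p\in H$ be a point of $\A$. Call the pair $(H,p)$ \emph{oblique} if $z_H$ is neither a multiple of $p$ nor orthogonal to $p$. We first prove:
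\begin{equation}\label{partner}\tag{$\ast$}
\text{if $(H,p)$ is oblique, then some line $H'\ni p$ satisfies $z_{H'}\in\C^*v_H$.}
\end{equation}
Taking adjoints, we may assume $\kappa_H>0$. Note that Lemma~\ref{nonnull} applies here, as its proof uses only \eqref{flat}.

\medskip
\textbf{Case (I): $p=H\cap H'$ is double.} The projections $A_H(s)$ and $A_{H'}(s)$ commute, so their product is a projection. It vanishes for $s=0$, hence for all $s$. If $\kappa_{H'}>0$, this gives $z_H\in H\cap H'$, which is excluded. So $\kappa_{H'}<0$, and the relation $A_{H'}(s)A_H(s)=0$ becomes
$$
\langle z_H,v_{H'}\rangle+\langle v_H,z_{H'}\rangle=0,\qquad\langle z_H,z_{H'}\rangle=0.
$$
In the orthonormal basis $(v_H,v_{H'},p)$, write $z_H=(0,a,b)$ and $z_{H'}=(a',0,b')$, where $ab\neq0$. The first equation gives $a'\neq0$ and the second gives $b'=0$. This is \eqref{partner}.

\medskip
\textbf{Case (II): $p$ is multiple and $\kappa_p\leq0$.} Then $z_H\perp p$, by hypothesis or by Lemma~\ref{nonnull}. So this case does not occur.

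\medskip
\textbf{Case (III): $p$ is multiple and $\kappa_p>0$.} By Lemma~\ref{nonnull}, we have $B_p=\kappa_p\,p\otimes\xi$ for a linear form $\xi$ with $\xi(p)=0$. For a line $K\ni p$, the other conclusions of that lemma read:
\begin{align*}
\langle z_K,p\rangle&=\xi(v_K),&\xi(z_K)&=0&&\text{if }\kappa_K>0,\\
\langle z_K,p\rangle&=0,&\xi(v_K)&=0&&\text{if }\kappa_K<0.
\end{align*}
Take $K=H$. Since $(H,p)$ is oblique, $\xi$ is nonzero and its kernel is the span of $p$ and $z_H$, that is, $H$. So for $K\neq H$ with $\kappa_K>0$, the vector $z_K$ is a multiple of $p$, and $P_pB_K=0$.

Now $P_pB_p=0$ while $P_pB_H\neq0$. There is therefore a line $H'\ni p$ with $\kappa_{H'}<0$ and $z_{H'}\neq0$. It satisfies $v_{H'}\in\ker\xi=H$, and $z_{H'}$ is orthogonal to $p$ and to $v_{H'}$. Hence $z_{H'}\in\C^*v_H$, and \eqref{partner} is proved.

\medskip
\textbf{Counting.} Let $n$ be the number of lines with $z_H\neq0$. In \eqref{partner}, the line $H'$ determines $H$, and then $p=H\cap H'$. So there are at most $n$ oblique pairs.

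On the other hand, suppose that $z_H\neq0$. At most two points of $H$ are not oblique, so at least one is, by Lemma~\ref{combinatorics}. A pair $(H,p)$ is oblique exactly when $z_H$ is not an eigenvector of $P_p$, and then $\kappa_{H,p}\neq0$ by Case~(II). Equation \eqref{restricted} shows that this cannot happen for exactly one point of $H$. So there are at least $2n$ oblique pairs, and $n=0$.
\end{proof}

\subsection{Construction of the Hermitian forms}\label{end}

Proposition~\ref{rankthree} shows that $z_H\in M$ for every irreducible flat $M\subset H$ of codimension three. By Lemma~\ref{combinatorics}, $z=0$. We have proved:

\begin{prop}\label{unitary}
If the exponents and $t\in(0,t_0)$ are rational, then $\nabla=\nabla'$. In particular $\rho_t$ is unitary.
\end{prop}

Now let the exponents be real. Fix loops $\gamma_j$, finite in number, that generate $\pi_1(V^\circ)$ and include a meridian of each hyperplane. Consider the linear equations in $\Phi\in\End(V)$:
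\begin{equation}\label{invariance}
\rho_{\bar t}(\gamma_j)^*\,\Phi\,\rho_t(\gamma_j)=\Phi.
\end{equation}
Their coefficients are entire in $t$. For real $t$, their Hermitian solutions are the $\nabla^t$-flat Hermitian forms.

Parallel transport along the $\gamma_j$ depends continuously on $(v_H,\kappa_H)$ and on $t$, and having a nonzero solution is a closed condition. By Lemma~\ref{rational} and Proposition~\ref{unitary}, the system \eqref{invariance} has a nonzero solution for every $t\in(0,t_0)$. Its sheaf of holomorphic solutions $\mathcal K$ is therefore nonzero. As the kernel of a map of vector bundles on the curve $\C$, it is a subbundle of $\End(V)\otimes\OO_\C$.

For a meridian $\gamma$ of $H$, we have $\rho_t(\gamma)=\id+2\pi it\kappa_HP_H+O(t^2)$. If $\Phi(t)$ is a section of $\mathcal K$ near $0$, the terms of order one in \eqref{invariance} give $[\Phi(0),P_H]=0$ for all $H$. So $\Phi(0)$ is a scalar, and $\mathcal K$ has rank one.

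Let $\Phi$ be a nowhere vanishing section of $\mathcal K$ over $\C$. Then $\Phi(\bar t)^*$ is another one, so it equals $e^{g(t)}\Phi(t)$ for an entire function $g$. Comparing norms shows that $g$ is purely imaginary on $\R$. Hence $e^{g/2}\Phi$ is Hermitian on $\R$, and a real multiple of it equals $\id$ at $t=0$. This proves Theorem~A.\qed

\section{Proof of Theorem B and Corollary C}

From now on the exponents are positive, so that $B_H=z_H\otimes v_H^*$ for any family $z$. Recall that $B_0=\sum_H\kappa_HB_H$.

\subsection{First order deformations}

We describe a first order deformation of $\A$ by normals $v_H+\varepsilon z_H$, with $z_H\in H$ and $\varepsilon^2=0$. It preserves a multiple flat $L$ if and only if there is a linear map $\xi:L^\perp\to L$ such that $(\id-P_L)z_H=\xi v_H$ for all $H\supset L$. By \eqref{tight}, the only candidate for $\xi$ is
$$
\xi_L:=\kappa_L^{-1}(\id-P_L)B_L.
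$$

\begin{lemm}\label{identity}
Every family $z$ satisfies
\begin{multline*}
\sum_{L\text{ multiple}}\|P_LB_L\|^2+\sum_{L=H\cap K\text{ double}}\kappa_H\kappa_K\left(|P_Lz_H|^2+|P_Lz_K|^2\right)\\
=\|B_0\|^2+\sum_{L\text{ multiple}}\kappa_L\sum_{H\supset L}\kappa_H\left|(\id-P_L)z_H-\xi_Lv_H\right|^2.
\end{multline*}
\end{lemm}

\begin{proof}
If $H\cap K$ is double, then $B_H$ and $B_K$ are orthogonal. Hence
\begin{equation}\label{pairs}
\sum_{L\text{ multiple}}\|B_L\|^2=\|B_0\|^2+\sum_H(b_H-1)\kappa_H^2|z_H|^2.
\end{equation}
By \eqref{tight}, the term of $L$ on the right-hand side of the lemma equals
\begin{equation}\label{bessel}
\kappa_L\sum_{H\supset L}\kappa_H|(\id-P_L)z_H|^2-\|(\id-P_L)B_L\|^2.
\end{equation}
Fix $H$. Applying \eqref{tight} to $v_H$, we see that the $\kappa_L$ of the multiple flats $L\subset H$ have sum $\kappa_0+(b_H-1)\kappa_H$. Together with \eqref{restricted}, this gives
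$$
\sum_{L\subset H\text{ multiple}}\kappa_L|(\id-P_L)z_H|^2=(b_H-1)\kappa_H|z_H|^2+\sum_{L=H\cap K\text{ double}}\kappa_K|P_Lz_H|^2.
$$
Multiply by $\kappa_H$, sum over $H$, and combine with \eqref{pairs} and \eqref{bessel}.
\end{proof}

\begin{defi}
A family $z$ is \emph{harmonic} if both sides of this identity vanish.
\end{defi}

The left-hand side vanishes when $B_L(V)\subset L$ for multiple $L$ and $z_H\in L$ for double $L\subset H$. The right-hand side vanishes when $B_0=0$ and $z$ preserves all the flats $L$.

\subsection{Vanishing of harmonic families}

\begin{prop}\label{harmonic}
Every harmonic family is zero.
\end{prop}

The essential step is the following lemma.

\begin{lemm}\label{polar}
Assume that $r=3$ and that $z$ is harmonic. If a point $p$ lies on at least four lines, then $z_H\perp p$ for every $H\ni p$.
\end{lemm}

\begin{proof}
We work over $\C[\varepsilon]/(\varepsilon^2)$. Put $w_H:=v_H+\varepsilon z_H$ and $A_H:=w_H\otimes h_H$. Since $z$ is harmonic:
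\begin{itemize}
\item $A_HA_K=0$ if $H\cap K$ is double,
\item for multiple $L$, the sum $\sum_{H\supset L}\kappa_HA_H$ is $\kappa_L$ times the projection $P_L+\varepsilon\xi_L$, whose image contains the $w_H$ with $H\supset L$,
\item $\sum_H\kappa_HA_H=\kappa_0\,\id$.
\end{itemize}
So \eqref{flat} holds. Equivalently, for fixed $y$ the endomorphisms
$$
\theta_y(x):=\sum_H\kappa_HA_H\frac{h_H(x)}{h_H(y)}
$$
commute with one another. Let $\pi:=P_p+\varepsilon\xi_p$, and let $\Pi$ be its image, a free module of rank two. For $x,x'\in\Pi$ with $x$ general, set
$$
\eta_x(x'):=\sum_{H\ni p}\kappa_HA_H\frac{h_H(x')}{h_H(x)},\qquad
\zeta(x):=\sum_{K\not\ni p}\kappa_KA_K\frac{h_K(x)}{h_K(p)},\qquad
\tau(x,x'):=\pi\zeta(x)x'.
$$
The map $\tau:\Pi\times\Pi\to\Pi$ is bilinear and symmetric. We also have $\eta_x(x)=\kappa_p\pi$ and $\eta_x(x')x=\kappa_px'$.

At $y=p+sx$ we have $\theta_y(x')=s^{-1}\eta_x(x')+\zeta(x')+O(s)$. The coefficient of $s^{-1}$ in $[\theta_y(x),\theta_y(x')]=0$ is
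$$
[\kappa_p\pi,\zeta(x')]+[\zeta(x),\eta_x(x')]=0.
$$
Evaluate this on $x$ and apply $\pi$. The first bracket disappears, and we obtain
\begin{equation}\label{tau}
\kappa_p\tau(x,x')=\eta_x(x')\tau(x,x)=\sum_{H\ni p}\kappa_H\frac{h_H(x')\,h_H(\tau(x,x))}{h_H(x)}\,w_H.
\end{equation}
The left-hand side is polynomial in $x$. So $h_H(\tau(x,x))$ vanishes where $h_H(x)$ does, for each $H\ni p$. The binary cubic $\det(x,\tau(x,x))$ then has four zeros that are distinct modulo $\varepsilon$, and it vanishes identically. Thus $\tau(x,x)=\lambda(x)x$ for a linear form $\lambda$. Now \eqref{tau} gives $\tau(x,x')=\lambda(x)x'$, and the symmetry of $\tau$ forces $\tau=0$.

Write $\id-\pi=p\otimes\psi$, so that $h_K(\pi w_K)=1-\psi(w_K)h_K(p)$. The trace of $\tau(x,\cdot)$ is
$$
0=\sum_{K\not\ni p}\kappa_K\frac{h_K(x)}{h_K(p)}-\psi\Big(\sum_{K\not\ni p}\kappa_KA_Kx\Big).
$$
The last term is $(\kappa_0-\kappa_p)\psi(x)=0$. So $\Pi$ is annihilated by the linear form
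$$
\varphi:=\sum_{K\not\ni p}\kappa_K\frac{h_K}{h_K(p)},
$$
which does not involve $\varepsilon$. For $v\in p^\perp$ we have $v+\varepsilon\xi_pv\in\Pi$, whence $\varphi(\xi_pv)=0$. Since $\xi_pv$ is a multiple of $p$ and $\varphi(p)>0$, we get $\xi_p=0$. Therefore $(\id-P_p)z_H=\xi_pv_H=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{harmonic}]
Assume first that $r=3$, and let $p\in H$. If $p$ is double, then $z_H\in\C p$. The same holds if $p$ lies on three lines. Indeed, the $P_pB_K$ with $K\ni p$ are nilpotent endomorphisms of the plane $p^\perp$ that vanish on three distinct lines. The nonzero ones are linearly independent, so $P_pB_p=0$ forces all of them to vanish. At the remaining points $z_H\perp p$, by Lemma~\ref{polar}. If $z_H\neq0$, the line $H$ thus contains at most two points of $\A$, contradicting Lemma~\ref{combinatorics}.

In general, let $M$ be an irreducible flat of codimension three. The family $(P_Mz_H)_{H\supset M}$ is harmonic for the localization at $M$, as the left-hand side of Lemma~\ref{identity} shows. So $z_H\in M$ for every such $M\subset H$, and $z_H=0$ by Lemma~\ref{combinatorics}.
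\end{proof}

\begin{proof}[Proof of Theorem B]
$(i)$ The deformations induced by $X\in\End(V)$ are the families $((\id-P_H)Xv_H)_H$. After subtracting one of them, we may assume that the given deformation $z$ is orthogonal to all of them for the inner product $\sum\kappa_H\langle\cdot,\cdot\rangle$. This means that $B_0=0$. So $z$ is harmonic, and it vanishes.

$(ii)$ Write $A_H=(v_H+z_H)\otimes v_H^*$ with $z_H\in H$. If $H\cap K$ is double, then $A_H$ and $A_K$ are commuting projections of rank one with distinct kernels. Their product is zero, so $z_H\in H\cap K$. If $L$ is multiple, then $\sum_{H\supset L}\kappa_HA_H$ vanishes on $L$ and preserves each $H\supset L$. It has three eigenlines in $V/L$, so it is a scalar there, equal to $\kappa_L$ by its trace. Thus $B_L(V)\subset L$. So $z$ is harmonic, and it vanishes.
\end{proof}

\subsection{Arithmetic consequences}

\begin{proof}[Proof of Corollary C$(i)$]
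The labelled arrangements with a given intersection lattice form a scheme of finite type. By Theorem~B$(i)$, the $\GL(V)$-orbit of $\A$ is open in it. There are finitely many open orbits and finitely many lattices, which gives the first claim.

For positive exponents, Lemma~\ref{rational} moves $\A$ only by a linear map. So we may assume that the exponents are rational. Let $k$ be the field generated by the traces of products of the $P_H$; it is finitely generated. Let $\sigma$ be an automorphism of $\C$, acting through a basis of $V$. By Remark~\ref{criterion}, the arrangement $\sigma\A$ has a Dunkl inner product with the same exponents. By Theorem~B$(ii)$, its orthogonal projections are the $\sigma(P_H)$.

The first claim now shows that each trace has finitely many conjugates, so $k$ is a number field. Reversing a product of orthogonal projections conjugates its trace, and this applies to the $P_H$ as well as to the $\sigma(P_H)$. Hence complex conjugation preserves $k$ and commutes with every $\sigma$ on $k$. So $k$ is totally real or CM.

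Finally, by irreducibility the $k$-algebra generated by the $P_H$ is a $k$-form of $\End(V)$. It is split because it contains a projection of rank one. So the $P_H$, and their kernels, are defined over $k$ in a suitable basis.
\end{proof}

\begin{proof}[Proof of Corollary C$(ii)$]
After rescaling $t$, we may assume that $\kappa_0$ and all the $\kappa_H$ and $\kappa_L$ are integers. It suffices to treat the local systems $\VV_t$ on $U$, defined for all $t\in\C$, because their monodromy differs from $\rho_t$ by powers of $e^{2\pi it}$.

\emph{Rigidity.} Let $t\in(0,t_0)$ be rational. By Proposition~\ref{unitary}, $\nabla$ is unitary. So every $\beta\in H^0(Y,\Omega_Y^1\otimes\End\E)^G$ is $\nabla$-closed, and the family $z$ of Lemma~\ref{forms} satisfies \eqref{flat} to first order in $s$. At a double flat $H\cap K$ this reads $P_HB_K=P_KB_H$, which gives $z_H,z_K\in H\cap K$. With the last claim of Lemma~\ref{forms}, we see that $z$ is harmonic, so $\beta=0$. The Hodge decomposition then yields
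\begin{equation}\label{H1}
H^1(Y,\End\VV_Y)^G=0.
\end{equation}
A local system on $U$ with the same conjugacy classes of local monodromy as $\VV_t$ also extends to a $G$-equivariant local system on $Y$. By \eqref{H1}, the irreducible local system $\VV_t$ is isolated among these.

\emph{Periodicity.} Let $\mathfrak X$ be the $\GL_r$-character variety of $U$. Let $Z\subset\C^*\times\mathfrak X$ be the Zariski closure of the entire curve $t\mapsto(e^{2\pi it},[\VV_t])$. It is irreducible.

For a meridian $\mu$ of a component of $D$, the characteristic polynomial of $\rho(\mu)$ at a point $(x,[\rho])\in Z$ is determined by $x$. Moreover, for every loop $\gamma$, the identity
$$
\tr\Big(\rho(\gamma)\prod_\lambda(\rho(\mu)-x^\lambda)\Big)=0
$$
holds on $Z$, where $\lambda$ runs through the distinct eigenvalues of $R/t$. Indeed, both facts hold along the entire curve for small $t$.

Take $t\in(0,t_0)$ rational and $x=e^{2\pi it}$, so that the $x^\lambda$ are distinct. By Burnside's theorem, an irreducible $\rho$ in the fibre of $Z$ over $x$ has the same local monodromy classes as $\VV_t$. So $[\VV_t]$ is isolated in this fibre, and $\dim Z=1$.

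Each trace function $g(t)$ is therefore entire and algebraic over $\C(e^{2\pi it})$. Its translates by integers are roots of one polynomial, so two of them agree and $g$ is periodic. As the ring of traces is finitely generated, there is a common period $N$. An algebraic function that is holomorphic on $\C^*$ is a Laurent polynomial, so $g$ is a Laurent polynomial in $e^{2\pi it/N}$.

\emph{Integrality.} Let $j:U\to S$ be the inclusion. Esnault and Groechenig proved that an irreducible local system $\VV$ with finite determinant, quasi-unipotent local monodromy and $H^1(S,j_{!*}\End^0\VV)=0$ is defined over the ring of algebraic integers \cite[Thm.~1.1]{EG18}.

This applies to $\VV_t$ for rational $t\in(0,t_0)$. Its local monodromy is finite, and so is its determinant, because meridians generate $H_1(U)$. Since $f$ is finite and $Y$ is smooth, the group $H^1(S,j_{!*}\End\VV_t)$ is the one in \eqref{H1}.

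Taking $t=N/l$ for large primes $l$, we see that each of our Laurent polynomials has an integral value at $e^{2\pi i/l}$. The difference of two such roots of unity, for distinct primes, is a unit. Lagrange interpolation then shows that the coefficients are algebraic integers.
\end{proof}

\begin{thebibliography}{dBPV26}
\footnotesize

\bibitem[CHL05]{CHL05} W.~Couwenberg, G.~Heckman and E.~Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005), 69--161.

\bibitem[Dai25]{Dai25} L.~Dailly, \emph{Miyaoka--Yau equality and uniformization of log Fano pairs}, arXiv:2501.05887.

\bibitem[Dai26]{Dai26} L.~Dailly, \emph{Stability properties of adapted tangent sheaves on K\"ahler--Einstein log Fano pairs}, arXiv:2601.19608.

\bibitem[dBP22]{dBP22} M.~de Borbon and D.~Panov, \emph{Dunkl connections on $\C^2$ and spherical metrics}, arXiv:2209.05958.

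\bibitem[dBP24]{dBP24} M.~de Borbon and D.~Panov, \emph{A Miyaoka--Yau inequality for hyperplane arrangements in $\mathbb{CP}^n$}, arXiv:2411.09573.

\bibitem[dBP25]{dBP25} M.~de Borbon and D.~Panov, \emph{Polyhedral K\"ahler metrics on $\mathbb{CP}^n$}, arXiv:2510.17447.

\bibitem[dBP26]{dBP26} M.~de Borbon and D.~Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv:2601.15430.

\bibitem[dBPV26]{dBPV26} M.~de Borbon, D.~Panov and A.~P.~Veselov, \emph{Euclidean $\vee$-systems and real PK arrangements}, arXiv:2607.04859.

\bibitem[Don85]{Don85} S.~K.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985), 1--26.

\bibitem[EG18]{EG18} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018), 4279--4292.

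\bibitem[EV24]{EV24} P.~Etingof and A.~Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, preprint, 2024.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[KMM87]{KMM87} Y.~Kawamata, K.~Matsuda and K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987), 283--360.

\bibitem[Pan09]{Pan09} D.~Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol. 13 (2009), 2205--2252.

\bibitem[SV14]{SV14} V.~Schreiber and A.~P.~Veselov, \emph{On deformation and classification of $\vee$-systems}, J. Nonlinear Math. Phys. 21 (2014), 543--583.

\bibitem[Tia92]{Tia92} G.~Tian, \emph{On stability of the tangent bundles of Fano varieties}, Internat. J. Math. 3 (1992), 401--413.

\bibitem[UY86]{UY86} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

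\bibitem[YT76]{YT76} M.~Yoshida and K.~Takano, \emph{On a linear system of Pfaffian equations with regular singular points}, Funkcial. Ekvac. 19 (1976), 175--189.

\end{thebibliography}

\end{document}
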